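\documentclass[a4paper,12pt]{article}

\usepackage{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumitem}
\usepackage[linktoc=page]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}[definition]{Notation}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}

\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
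\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\newcommand\bbC{\mathbb{C}}
\newcommand\bbF{\mathbb{F}}
\newcommand\bbL{\mathbb{L}}
\newcommand\bbQ{\mathbb{Q}}
\newcommand\bbZ{\mathbb{Z}}
\newcommand\Gm{\mathbb{G}_{\mathrm{m}}}
\newcommand\bff{\mathbf{f}}
\newcommand\bfm{\mathbf{m}}
\newcommand\bfr{\mathbf{r}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fM{\mathfrak{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\HH{\mathrm{H}}
\newcommand\Hc{\mathrm{H}_{\mathrm{c}}}
\newcommand\rmT{\mathrm{T}}
\newcommand\sst{\mathrm{ss}}
\newcommand\nil{\mathrm{nil}}

\title{Purity and Betti numbers of quiver varieties with multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\setcounter{tocdepth}{1}

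\maketitle

\begin{abstract}
We determine the cohomology of generic quiver varieties with multiplicities, under a divisibility condition which holds for all Cartan matrices of finite or affine type. We prove that it is pure and generated by tautological classes, and we compute the Betti numbers by a formula extending those of Hua and Hausel. As an application, we prove the conjecture of Hausel--Wong--Wyss that open de Rham spaces have pure cohomology.
\end{abstract}

\tableofcontents

\section{Introduction}

Nakajima's quiver varieties \cite{Nak94} are Hamiltonian reductions attached to a \emph{symmetric} Kac--Moody algebra. For generic parameters, their cohomology is known in detail. It is pure and its Poincar\'e polynomial is a Kac polynomial \cite{CBVdB04}. It is computed by the formulas of Hua and Hausel \cite{Hua00,Hau10}, and it is generated by tautological classes \cite{MN18}. Purity and these formulas underlie the proofs of Kac's conjectures \cite{CBVdB04,Hau10,HLRV13}.

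A \emph{symmetrisable} Kac--Moody algebra is encoded by a quiver with multiplicities \cite{GLS17}. The gauge group is then a product of general linear groups over truncated polynomial rings, and is not reductive. Hoskins--Jackson--Vernet \cite{HJV26} recently found the crystals of irreducible highest-weight modules in the zero fibre of the corresponding moment map, and asked for a finer description of the geometry of their quotients. The generic fibres of the same moment map give symplectic varieties with Weyl group symmetries \cite{Yam10,TY}. Among them are Boalch's open de Rham spaces, which parametrise irregular connections on a trivial bundle over $\mathbb{P}^1$ \cite{Boa01,HWW23}.

In this paper, we extend the three results above to the generic fibres. The classical proof of purity compares the generic fibre with the stable locus of the zero fibre, which contracts onto a projective variety. With multiplicities, these two spaces can have different Betti numbers (Example~\ref{Exmp/B2}), and nilpotent quiver varieties need not have cell decompositions (Example~\ref{Exmp/A2}). We therefore use a different method.

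\paragraph*{Main results}

Let $(Q,\bfm)$ be a quiver with multiplicities. We call $\bfm$ \emph{nested} if, in every connected subquiver, the smallest multiplicity divides all the others. This holds whenever the multiplicities are totally ordered by divisibility. In particular, it holds for every symmetriser of a Cartan matrix of finite or affine type. It also holds for the quivers attached to open de Rham spaces, and it is preserved by framing.

Given a rank vector $\bfr$ and a central value $\lambda$ of the moment map, we consider
\[
\fM_\lambda(\bfr):=\mu^{-1}(\lambda)/\GL_{\bfm,\bfr}.
\]
Definitions, including those of the Euler form $\langle-,-\rangle$ and of generic parameters, are given in Section~\ref{Sect/prerequisites}. Framed quiver varieties $\fM_\lambda(\bfr,\bff)$, with arbitrary rank vector $\bfr$ and framing vector $\bff$, are a special case of the following results.

\begin{theoremAlph}[Proposition~\ref{Prop/construction}, Theorems~\ref{Thm/purity} and~\ref{Thm/tautological}]\label{MainThm/purity}
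Suppose that $\bfm$ is nested, $\bfr$ is indivisible and $\lambda$ is generic. Then $\fM_\lambda(\bfr)$ is empty or a smooth connected affine variety of dimension $2-2\langle\bfr,\bfr\rangle$. Its rational cohomology ring is generated by the Chern classes of the tautological bundles. In particular, it vanishes in odd degrees and is pure of Tate type.
\end{theoremAlph}

Write $P(Y):=\sum_j\dim\HH^{2j}(Y,\bbQ)\,u^j$. We call \emph{blocks} the connected components of the full subquiver on the vertices of multiplicity greater than one. Let $d_\Sigma$ be the smallest multiplicity in a block $\Sigma$. We denote by $Y_\Sigma(\bfr)$ a generic framed quiver variety of $(\Sigma,\bfm/d_\Sigma)$ of rank $\bfr\vert_\Sigma$, where the framing at $i$ is the sum of the $r_j$ over all edges joining $i$ to a vertex $j$ with $m_j=1$. Set
\begin{align*}
B_\bfr&:=\frac{\prod_\Sigma P(Y_\Sigma(\bfr))}{\prod_{m_i=1}(1-u)(1-u^2)\cdots(1-u^{r_i})},\\
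S&:=\sum_{\bfr^{(1)},\bfr^{(2)},\ldots}u^{\sum_{l,l'}\min(l,l')\langle\bfr^{(l)},\bfr^{(l')}\rangle}\prod_{l\geq1}B_{\bfr^{(l)}}\,z^{l\bfr^{(l)}},
\end{align*}
where the sum runs over sequences of rank vectors, almost all zero.

\begin{theoremAlph}[Theorem~\ref{Thm/purity}]\label{MainThm/formula}
Under the assumptions of Theorem~\ref{MainThm/purity}, we have
\[
P(\fM_\lambda(\bfr))=u^{-\langle\bfr,\bfr\rangle}(1-u)\cdot[z^\bfr]\log S.
\]
\end{theoremAlph}

The varieties $Y_\Sigma(\bfr)$ have smaller multiplicities, so finitely many applications of the formula give all Betti numbers, and these do not depend on $\lambda$. When $\bfm=(1,\ldots,1)$ there are no blocks and we recover Hua's formula. In finite type two applications suffice. For framed quivers, the resulting polynomials are invariant under the Weyl group, and they are non-zero exactly on the weights of the irreducible module with highest weight $\sum_if_i\varpi_i$ (Proposition~\ref{Prop/weights}).

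Hausel--Wong--Wyss \cite{HWW23} computed the weight polynomials of generic open de Rham spaces. They conjectured that the cohomology of these spaces is pure, so that their formula gives the Betti numbers. This was known when only one pole is irregular, since the space is then a Nakajima quiver variety \cite{HY14}.

\begin{theoremAlph}[Section~\ref{Sect/deRham}]\label{MainThm/deRham}
The generic open de Rham spaces of \cite{HWW23} have pure cohomology, generated by tautological classes, in any rank and for any number of poles of any orders.
\end{theoremAlph}

The proof of purity starts by performing the reduction at the blocks. This presents $\fM_\lambda(\bfr)$ as a reduction of jet schemes of the varieties $Y_\Sigma(\bfr)$ by a \emph{reductive} group $H$. Its cohomology is then that of an exponential sum over the Lie algebra of $H$. On jet schemes the stationary phase approximation is exact, which allows us to compute the contribution of nilpotent elements and to see that it is pure. Finally, an auxiliary stability condition embeds the cohomology of $\fM_\lambda(\bfr)$ into this contribution. Tautological generation is deduced from purity using a modular compactification.

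\paragraph*{Relation to other works}

Fourier transforms were applied to quiver varieties in \cite{Hau10}, and to jets of regular semisimple orbits in \cite{HWW23}. The idea of deducing purity from a stratification by the Jordan type of a nilpotent endomorphism is due to Davison \cite{Dav18,Dav23}. Section~\ref{Sect/tautological} adapts the method of McGerty--Nevins \cite{MN18,MN21} to a compactification whose boundary contains modules which are not locally free.

Purity is proved in \cite{HJV25}, by means of torus actions, for several moduli spaces defined by non-reductive GIT. Vernet \cite{Ver23} proves purity for constant multiplicity $m$ and $\bfr=(1,\ldots,1)$, with parameters divisible by $\epsilon^{m-1}$. For $m>1$ these parameters are not generic in our sense. Fei \cite{Fei26} attaches different counting polynomials to a symmetrisable Cartan matrix, using species; these are traces of a diagram automorphism and can have negative coefficients. We do not know whether Theorem~\ref{MainThm/purity} holds for multiplicities which are not nested.

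\paragraph*{Notation and conventions.}
The base field is $k=\bbC$, except for the reductions to finite fields explained in Section~\ref{Sect/exponential}. Quivers have no loop arrows. From Section~\ref{Sect/construction} on, $\bfm$ is nested. We compare rank vectors coordinatewise.

\section{Prerequisites on quiver moduli}\label{Sect/prerequisites}

In this section, we fix notation, mostly as in \cite[\S 2]{HJV26}, and define generic parameters.

\subsection{Quivers with multiplicities and moment maps}

Let $k_m:=k[\epsilon]/(\epsilon^m)$ and let $\res\colon k_m\to k$ be the coefficient of $\epsilon^{m-1}$. If $d$ divides $m$, we embed $k_d$ in $k_m$ by $\epsilon\mapsto\epsilon^{m/d}$. Put $m_{ij}:=\gcd(m_i,m_j)$. The doubled quiver $\overline{Q}$ has an involution $a\mapsto a^*$, and we set $\sgn(a)=1=-\sgn(a^*)$ for $a\in Q_1$.

A representation of $(\overline{Q},\bfm)$ consists of $k_{m_i}$-modules $M_i$ and $k_{m_{ij}}$-linear maps $x_a\colon M_i\to M_j$ for $a\colon i\to j$. It is \emph{locally free} if each $M_i$ is free. Subrepresentations are not assumed to be locally free. The representations on $V_i:=k_{m_i}^{\oplus r_i}$ form a symplectic vector space $R(\overline{Q},\bfm;\bfr)=\rmT^*R(Q,\bfm;\bfr)$, with an action of $\GL_{\bfm,\bfr}:=\prod_i\GL_{r_i}(k_{m_i})$. The Euler form is
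\[
\langle\bfr,\bfr'\rangle:=\sum_{i\in Q_0}m_ir_ir'_i-\sum_{(a\colon i\to j)\in Q_1}\lcm(m_i,m_j)\,r_ir'_j.
\]

Given $a\colon i\to j$ and a $k_{m_{ij}}$-linear map $w$ between two $k_{m_j}$-modules, the map
\[
T_a(w):=\sum_{f=0}^{e-1}\epsilon^fw\epsilon^{e-1-f},\qquad e=m_j/m_{ij},
\]
is $k_{m_j}$-linear. If $w$ is an endomorphism of a free module, a computation in the basis $1,\epsilon,\ldots,\epsilon^{e-1}$ of $k_{m_j}$ over $k_{m_{ij}}$ gives
\begin{equation}\label{Eqn/trace}
\res\tr_{k_{m_j}}T_a(w)=\res\tr_{k_{m_{ij}}}w.
\end{equation}
The moment map has components $\mu_j(x)=\sum_{t(a)=j}\sgn(a)\,T_a(x_ax_{a^*})$, where $a$ runs over $\overline{Q}_1$. By \eqref{Eqn/trace}, we have
\begin{equation}\label{Eqn/traceMoment}
\sum_{i\in Q_0}\res\tr\mu_i(x)=0.
\end{equation}

\subsection{Generic parameters and framings}

Let $\lambda\in\prod_ik_{m_i}$. A \emph{$\lambda$-module} is a locally free representation of $(\overline{Q},\bfm)$ with $\mu_i=\lambda_i\cdot\mathrm{Id}$ for all $i$. By \eqref{Eqn/traceMoment}, its rank satisfies $\sum_ir_i\res\lambda_i=0$.

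For $d\geq2$, let $Q^{(d)}$ be the full subquiver on the vertices with $d\mid m_i$. We equip it with the multiplicities $m_i/d$ and with the truncations $\lambda_i^{(d)}\in k_{m_i/d}$ of the $\lambda_i$.

\begin{definition}\label{def/generic}
The parameter $\lambda$ is \emph{generic} for $\bfr\ne\mathbf{0}$ if:
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $\sum_ir_i\res\lambda_i=0$, and $\bfr$ is not the sum of the ranks of two non-zero $\lambda$-modules;
\item\label{G2} for all $d\geq2$, the quiver $Q^{(d)}$ has no non-zero $\lambda^{(d)}$-module of rank at most $\bfr$.
\end{enumerate}
\end{definition}

Suppose that $\bfr$ is indivisible. Applying \eqref{Eqn/traceMoment} to $Q$ and to the quivers $Q^{(d)}$, we see that all $\lambda$ with $\sum_ir_i\res\lambda_i=0$ are generic, outside of finitely many proper linear subspaces.

Given $\bff\in\bbZ_{\geq0}^{Q_0}$, the framed quiver $Q_\bff$ has an additional vertex $\infty$ of multiplicity one and $f_i$ arrows $\infty\to i$. We extend $\bfr$ and $\lambda$ by $r_\infty=1$ and $\lambda_\infty=-\sum_ir_i\res\lambda_i$, and write $\fM_\lambda(\bfr,\bff)$ for the resulting quotient. The extended rank vector is indivisible, and the equation at $\infty$ follows from the others by \eqref{Eqn/traceMoment}. Condition \ref{G1} holds as soon as $Q$ has no non-zero $\lambda$-module of rank at most $\bfr$.

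\section{Construction of generic quiver varieties}\label{Sect/construction}

In this section, we construct $\fM_\lambda(\bfr)$ as a reductive quotient of a subvariety of a product of jet schemes. We assume that $\lambda$ satisfies \ref{G2} for $\bfr$, and hence for all smaller rank vectors.

\subsection{Reduction along a block}

Let $I$ be the set of vertices of multiplicity one. Fix a block $\Sigma$, put $d:=d_\Sigma$ and write $k_d=k[t]/(t^d)$. Since $\bfm$ is nested, $d$ divides $m_i$ for all $i\in\Sigma$, and $t$ acts on $V_i$ by $\epsilon^{m_i/d}$.

For $i\in\Sigma$, let $F_i$ be the direct sum of the $V_j$ over all edges joining $i$ to a vertex $j\in I$. By adjunction, the arrows along these edges amount to $k_{m_i}$-linear maps
\[
\alpha_i\colon F_i\otimes k_{m_i}\to V_i,\qquad\beta_i\colon V_i\to F_i\otimes k_{m_i}.
\]
After absorbing signs, they contribute $\alpha_i\beta_i$ to $\mu_i$. Thus all arrows meeting $\Sigma$ are $k_d$-linear and can be reduced modulo $t$. The result is a representation with multiplicities $m_i/d$ on $\Sigma$ and with the same spaces at the vertices of $I$. We may also view it as a representation of $(\Sigma,\bfm/d)$ framed by the $F_i$. By \ref{G2}, the parameter $\lambda^{(d)}$ is generic for this framed quiver, and we use it to define $Y_\Sigma(\bfr)$.

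\begin{lemma}\label{Lem/simple}
Suppose that $x\in R(\overline{Q},\bfm;\bfr)$ satisfies $\mu_i(x)=\lambda_i$ for all $i\notin I$. Then every subrepresentation $N$ of $x$ is locally free. In particular, if $\lambda$ is generic, every $\lambda$-module of rank $\bfr$ is simple.
\end{lemma}

\begin{proof}
We argue by induction on the largest multiplicity. Let $\Sigma$ be a block. For $i\in\Sigma$ and $0\leq j<d$, let $N_i^j\subset V_i/tV_i$ be the image of $\{v\mid t^jv\in N_i\}$. These spaces increase with $j$, and $\dim N_i=\sum_j\dim N_i^j$. For each $j$, together with the part of $N$ on $I$, they form a subrepresentation of the reduction of $x$ modulo $t$. By induction, they are free over $k_{m_i/d}$.

The quotient $N^{d-1}/N^0$ vanishes on $I$, so it is a $\lambda^{(d)}$-module for $\Sigma$. By \ref{G2}, it is zero. Hence $\dim N_i=d\cdot\dim N_i^0$. Lifts to $N_i$ of a basis of $N_i^0$ span a free $k_{m_i}$-module of this dimension, so $N_i$ is free. The last claim now follows from \ref{G1}.
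\end{proof}

\subsection{Quiver varieties as reductions of jet schemes}

\begin{notation}
We write $\GL_{\bfm,\bfr}=H\times G_+$, where $H:=\prod_{i\in I}\GL_{r_i}$, and let $\fh$ be the Lie algebra of $H$. Let $\mu_+:=(\mu_i)_{i\notin I}$, and let $R_I$ be the representation space of the full subquiver of $Q$ on $I$. We denote by $\Res$ the Weil restriction from $k_d$ to $k$.
\end{notation}

\begin{proposition}\label{Prop/construction}
\begin{enumerate}[label=\emph{\roman*})]
\item For each block $\Sigma$, there is a smooth affine symplectic $k_{d_\Sigma}$-scheme $\cY_\Sigma$ with a Hamiltonian $H$-action and closed fibre $Y_\Sigma(\bfr)$, such that $\mu_+^{-1}(\lambda)$ is a principal $G_+$-bundle over
\[
X_\bfr:=\rmT^*R_I\times\prod_\Sigma\Res\cY_\Sigma.
\]
The map $(\mu_i)_{i\in I}$ descends to a map $\nu\colon X_\bfr\to\fh$, which is the sum of the moment map of $\rmT^*R_I$ and of the residues of the moment maps of the $\cY_\Sigma$.
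\item If $\lambda$ is generic, $\mu^{-1}(\lambda)$ is a principal $\GL_{\bfm,\bfr}/\Gm$-bundle over a smooth affine variety $\fM_\lambda(\bfr)$, which is empty or of pure dimension $2-2\langle\bfr,\bfr\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove both statements by induction on the largest multiplicity. The arrows meeting $\Sigma$ form a free $k_d$-module, and its symplectic form is the residue of a $k_d$-bilinear symplectic form. The gauge group of $\Sigma$ is the Weil restriction of a smooth affine group scheme over $k_d$, and the equations $\mu_i=\lambda_i$, $i\in\Sigma$, define a fibre of its moment map over $k_d$.

By ii) for the framed quiver of $(\Sigma,\bfm/d)$, the action on the closed fibre is free with affine quotient $Y_\Sigma(\bfr)$. A moment map is smooth at points with trivial stabiliser. So the quotient stack $\cY_\Sigma$ is smooth over $k_d$. It is an affine scheme because its closed fibre is, and it is symplectic by reduction. Weil restriction preserves torsors under smooth groups, which gives i).

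For ii), all stabilisers are equal to $\Gm$ by Lemma~\ref{Lem/simple}. So $\mu$ is smooth along $\mu^{-1}(\lambda)$, as a map to the hyperplane \eqref{Eqn/traceMoment}. If $H$ is trivial, then $X_\bfr$ is empty by \ref{G2}. Otherwise, the reductive group $H/\Gm$ acts freely on the smooth affine variety $\nu^{-1}(\lambda)$, and we conclude by Luna's slice theorem.
\end{proof}

Infinitesimal deformations of a smooth affine variety are trivial, equivariantly for a reductive group. We fix $H$-equivariant isomorphisms
\begin{equation}\label{Eqn/trivialisation}
\cY_\Sigma\simeq Y_\Sigma(\bfr)\times\Spec k_{d_\Sigma}.
\end{equation}
They identify $\Res\cY_\Sigma$ with the scheme of $(d_\Sigma-1)$-jets of $Y_\Sigma(\bfr)$. The symplectic form and the moment map may still depend on $t$.

Let $U$ be the kernel of $\GL_{\bfm,\bfr}\to\GL_\bfr:=\prod_i\GL_{r_i}$ and put $\widetilde{X}_\bfr:=\mu_+^{-1}(\lambda)/U$. This is a principal $\prod_{i\notin I}\GL_{r_i}$-bundle over $X_\bfr$, pulled back from $\prod_\Sigma Y_\Sigma(\bfr)$. In particular, it is a smooth affine $\GL_\bfr$-variety.

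\begin{lemma}\label{Lem/fixedPoints}
\begin{enumerate}[label=\emph{\roman*})]
\item Let $\gamma$ be a cocharacter of $\GL_\bfr$ with weight spaces of ranks $\bfr_1,\ldots,\bfr_s$. Then direct sum gives $\widetilde{X}_\bfr^\gamma\simeq\prod_j\widetilde{X}_{\bfr_j}$.
\item Let $\SL_2\to H$ be a homomorphism, and let $r_i^{(l)}$ be the multiplicity in $V_i$, $i\in I$, of the irreducible representation $L_l$ of dimension $l$. Then $(M^{(l)})_l\mapsto\bigoplus_lM^{(l)}\otimes L_l$ gives
\[
Y_\Sigma(\bfr)^{\SL_2}\simeq\bigsqcup\ \prod_{l\geq1}Y_\Sigma(\bfr^{(l)}),
\]
where the union runs over all choices of $r_i^{(l)}$, $i\in\Sigma$, with $\sum_llr_i^{(l)}=r_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $U$ acts freely, a $\gamma$-stable orbit $U\cdot x$ determines a lift of $\gamma$ to $\GL_{\bfm,\bfr}$ which fixes $x$. Any two lifts of $\gamma$ are conjugate under $U$. So the orbit contains a $\gamma$-fixed point, unique up to $U^\gamma$. Likewise, a representative of a point of $Y_\Sigma(\bfr)^{\SL_2}$ determines an $\SL_2$-action on the modules at the vertices of $\Sigma$ which makes all arrows equivariant, and we take isotypic components. Both maps are therefore bijective morphisms of smooth varieties. The ranks are locally constant on the fixed loci, so they are isomorphisms.
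\end{proof}

\section{Prerequisites on exponential sums}\label{Sect/exponential}

In this section, we collect the facts on $\ell$-adic cohomology that we need.

The constructions of Section~\ref{Sect/purity} are made over $\bbC$ and involve finitely many varieties, morphisms and stratifications. They are thus defined over a finitely generated ring. Whenever we take cohomology there, we specialise to a sufficiently general closed point, with residue field $\bbF_q$, and keep the same notation. This preserves Betti numbers and weights \cite{Del74}.

Fix a non-trivial additive character $\psi$ of $\bbF_q$. Given a function $W$ on a quotient stack $\cX=[Z/G]$, with $G$ connected, let $\Hc(\cX,W)$ be the geometric compactly supported cohomology of the Artin--Schreier sheaf $\mathcal{L}_\psi(W)$. The alternating trace of Frobenius on it is $\vert G(\bbF_q)\vert^{-1}\sum_{z\in Z(\bbF_q)}\psi(W(z))$. Put $\bbL:=\Hc(\mathbb{A}^1)$.

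We call a graded Frobenius module \emph{even} if it vanishes in odd degrees and its only eigenvalue in degree $2j$ is $q^j$. Subquotients, extensions and tensor products of even modules are even. We use the following standard facts (see \cite{Del77}).
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} An affine-linear function which is not constant has no cohomology on an affine space. In particular, if $W$ is a linear form on a vector bundle $E\to B$ of rank $e$, which vanishes identically exactly over $B_0\subset B$, then $\Hc(E,W)=\Hc(B_0)\otimes\bbL^e$.
\item\label{E2} If $W$ is a quadratic form of constant rank $2s$ on $E$, and the signed discriminant of its non-degenerate quotient defines the trivial double cover of $B$, then $\Hc(E,W)=\Hc(B)\otimes\bbL^{e-s}$.
\end{enumerate}

\begin{lemma}\label{Lem/vanishing}
Let $Z$ be a smooth quasi-projective variety with a $\Gm$-action, such that every point has a limit at $0$. Let $W=W_0+\cdots+W_D$, where $W_j$ is homogeneous of degree $j$ and $D>0$. If $W_D$ has no critical point, then $\Hc(Z,W)=0$.
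\end{lemma}

\begin{proof}
By the Bia\l ynicki-Birula decomposition and base change, it suffices to treat the set of points attracted to a given fixed point $z$. This is an affine space with homogeneous coordinates of positive degrees. The differential of $W_D$ at $z$ is non-zero of degree $D$, so some coordinate $v$ of degree $D$ occurs linearly in $W_D$. For reasons of degree, $v$ occurs in no other monomial of $W$. We conclude by \ref{E1}.
\end{proof}

\section{Purity and Betti numbers}\label{Sect/purity}

In this section, we prove purity and Theorem~\ref{MainThm/formula}. Let $\bfr$ be indivisible and $\lambda$ generic. We prove Theorems~\ref{MainThm/purity} and~\ref{MainThm/formula} together, by induction on the largest multiplicity. We may thus assume that $\Hc(Y_\Sigma(\bfr'))$ is even for all blocks $\Sigma$ and all $\bfr'\leq\bfr$. This assumption is empty when $\bfm=(1,\ldots,1)$.

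If $H$ is trivial, then $X_{\bfr'}$ is empty for $\mathbf{0}<\bfr'\leq\bfr$ and there is nothing to prove. So we assume that $H$ is not trivial.

\begin{notation}
We set $Z_\bfr:=\widetilde{X}_\bfr\times\fh$ and
\[
\cX_\bfr:=[Z_\bfr/\GL_\bfr]=[X_\bfr\times\fh/H],\qquad W(x,\xi):=\sum_{i\in I}\tr\bigl(\xi_i(\nu_i(x)-\lambda_i)\bigr).
\]
A superscript $\nil$ denotes the closed locus where $\xi$ is nilpotent. We use the same notation for all $\bfr'\leq\bfr$.
\end{notation}

By \ref{E1}, we have
\begin{equation}\label{Eqn/Fourier}
\Hc(\cX_\bfr,W)=\Hc\bigl([\mu^{-1}(\lambda)/\GL_{\bfm,\bfr}]\bigr)\otimes\bbL^{\dim\fh},
\end{equation}
and likewise for $\bfr'\leq\bfr$.

\subsection{The nilpotent locus}

\begin{lemma}\label{Lem/stationaryPhase}
Let $\xi\in\fh$ be nilpotent and extend it to a homomorphism $\SL_2\to H$. Let $\Sigma$ be a block, $Y:=Y_\Sigma(\bfr)$ and $d:=d_\Sigma$, and let $h$ be the Hamiltonian of $\xi$ on $\cY:=\cY_\Sigma$. Then
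\[
\Hc(\Res\cY,\res h)\simeq\bigoplus_C\Hc(C)\otimes\bbL^{d(\dim Y+n_C)/2-\dim C},
\]
where $C$ runs over the connected components of $Y^{\SL_2}$ and $n_C:=\dim(\rmT_yY)^\xi$ for $y\in C$.
\end{lemma}

\begin{proof}
Let $Y^\xi$ be the zero scheme of the vector field $\xi$. Embedding $Y$ in a representation of $\SL_2$, we see that the diagonal torus contracts $Y^\xi$ onto $Y^{\SL_2}$. At a point $y\in Y^{\SL_2}$, there is an equivariant map $Y\to\rmT_yY$ which is \'etale at $y$, so $Y^\xi$ is smooth at $y$. By contraction, $Y^\xi$ is smooth everywhere. It is thus an affine space bundle over $Y^{\SL_2}$, and its component over $C$ has dimension $n_C$.

By \eqref{Eqn/trivialisation}, the critical scheme of $h$ relative to $k_d$ is $\cY^\xi=Y^\xi\times\Spec k_d$, which is smooth over $k_d$. The function $h$ has non-zero weight for the diagonal torus, so it lies in its Jacobian ideal and vanishes on $\cY^\xi$. As $\cY^\xi$ is affine, the formal Morse--Bott lemma identifies the completion of $\cY$ along $\cY^\xi$ with the completion of the normal bundle $\cN$, in such a way that $h$ becomes a non-degenerate quadratic form on $\cN$. We only use this identification up to a finite order.

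Now consider $\Res\cY\to Y$. Since $d\geq2$, the vector group $t^{d-1}\rmT_yY$ acts freely on the fibre over $y$, and it changes $\res h$ by the linear form $\mathrm{d}h_y$. By \ref{E1}, only the part over $Y^\xi$ contributes. This part is the vector bundle $t\cN$ over $\Res\cY^\xi$, on which $\res h$ is a quadratic form with radical $t^{d-1}\cN$. The subbundle $t^{\lceil d/2\rceil}\cN$ is isotropic. It equals its orthogonal if $d$ is even. If $d$ is odd, the quotient of its orthogonal by itself is $\cN/t\cN$, with the form $h\bmod t$.

We claim that the latter form has even rank and trivial signed discriminant. It suffices to check this over $Y^{\SL_2}$. Let $\iota\in H$ act on each $L_l$ by alternating signs on the weight spaces. By Lemma~\ref{Lem/fixedPoints}~ii), it fixes $Y^{\SL_2}$ pointwise, and it sends $h$ to $-h$. So its two eigenbundles in $\cN/t\cN$ are complementary and isotropic, which proves the claim.

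Over $C$, put $c:=\dim Y-n_C$. The bundle $t\cN$ has rank $(d-1)c$ and the form has rank $(d-2)c$, so \ref{E2} gives a factor $\bbL^{dc/2}$. The base is an iterated affine space bundle over $C$, of total dimension $dn_C$. The formula follows.
\end{proof}

\begin{proposition}\label{Prop/nilpotent}
For $\bfr'\leq\bfr$, the module $\Hc(\cX_{\bfr'}^\nil,W)$ is even. The trace of Frobenius on it is $q^{\dim X_{\bfr'}/2}\cdot[z^{\bfr'}]S$, evaluated at $u=q^{-1}$.
\end{proposition}

\begin{proof}
Only \ref{G2} is used, so we may write $\bfr$ for $\bfr'$. Stratify by the conjugacy class of $\xi$. The strata are the stacks $[X_\bfr/H_\xi]$. The centraliser $H_\xi$ is an extension of $\prod_l\prod_{i\in I}\GL_{r_i^{(l)}}$ by a connected unipotent group, so $\Hc(\mathrm{B}H_\xi)$ is even. On $X_\bfr$, the function $W(-,\xi)$ is a sum of functions on the factors, since $\tr\xi_i=0$. The factor $\rmT^*R_I$ contributes $\bbL^{\dim R_I+\dim R_I^\xi}$ by \ref{E1}. The other factors are even by Lemmas~\ref{Lem/fixedPoints} and~\ref{Lem/stationaryPhase} and the induction hypothesis. Evenness now follows from the Leray spectral sequence of $[X_\bfr/H_\xi]\to\mathrm{B}H_\xi$.

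The resulting terms are indexed by sequences $(\bfr^{(l)})$ with $\sum_ll\bfr^{(l)}=\bfr$. At a corresponding fixed point, we have an equality of virtual representations of $\SL_2$:
\[
2R_I+\sum_\Sigma d_\Sigma\,\rmT Y_\Sigma-2\fh=2R(Q,\bfm;\bfr)-2\mathfrak{gl}_{\bfm,\bfr}.
\]
Since $\dim(L_l\otimes L_{l'})^\xi=\min(l,l')$, taking $\xi$-invariants gives
\[
\dim R_I^\xi+\tfrac12\sum_\Sigma d_\Sigma n_{C_\Sigma}-\dim H_\xi=-\sum_{l,l'}\min(l,l')\langle\bfr^{(l)},\bfr^{(l')}\rangle.
\]
This is the exponent of $q=u^{-1}$ in $S$. By Poincar\'e duality, $q^{-\dim C}\vert C(\bbF_q)\vert=P(C)$, which gives the numerators of the $B_{\bfr^{(l)}}$. The product of their denominators is $q^{-\dim H_\xi}\vert H_\xi(\bbF_q)\vert$.
\end{proof}

\subsection{An auxiliary stability condition}

Since $\bfr$ is indivisible, we can fix $\chi\in\bbZ^{Q_0}$ with $\chi\cdot\bfr=0$ and $\chi\cdot\bfr'\ne0$ for $\mathbf{0}<\bfr'<\bfr$. The slope of $\bfr'$ is $\sigma(\bfr'):=\chi\cdot\bfr'/\sum_ir'_i$. Let $Z_{\bfr'}^\sst$ be the semistable locus of the affine variety $Z_{\bfr'}$ for the rational character $\prod_i\det^{\chi_i-\sigma(\bfr')}$, and let $\cX_{\bfr'}^\sst$ be its quotient stack.

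\begin{lemma}\label{Lem/strata}
For $\mathbf{0}<\bfr'\leq\bfr$, the stack $\cX_{\bfr'}$ has a stratification indexed by the sequences $(\bfr_1,\ldots,\bfr_s)$ of non-zero vectors with sum $\bfr'$ and strictly decreasing slopes. The stratum with $s=1$ is $\cX_{\bfr'}^\sst$. Each non-empty stratum $\cS$ satisfies
\begin{equation}\label{Eqn/stratum}
\Hc(\cS,W)\simeq\bbL^e\otimes\bigotimes_j\Hc(\cX_{\bfr_j}^\sst,W),\qquad 2e=\dim X_{\bfr'}-\sum_j\dim X_{\bfr_j},
\end{equation}
and the same holds for the nilpotent loci. Moreover, the map $\Hc(\cX_{\bfr'}^{\sst,\nil},W)\to\Hc(\cX_{\bfr'}^\nil,W)$ is injective.
\end{lemma}

\begin{proof}
We use the Hesselink stratification of the smooth affine variety $Z:=Z_{\bfr'}$ for the Euclidean norm on cocharacters \cite{Kir84,Hos14}. A stratum is attached to a rational cocharacter $\gamma$, with parabolic subgroup $P_\gamma$ and Levi subgroup $L$. Its centre $Z_\gamma\subset Z^\gamma$ is the semistable locus for $L$ and the character shifted by $\gamma$. The stratum is $\cS=[Z_\gamma^+/P_\gamma]$, where $Z_\gamma^+\to Z_\gamma$ is the affine space bundle of points attracted to $Z_\gamma$. It is smooth, and $\gamma$ has only negative weights on its normal bundle along $Z_\gamma$.

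By Lemma~\ref{Lem/fixedPoints}~i), we have $Z^\gamma=\prod_jZ_{\bfr_j}$, and the scalars of each factor of $L$ act trivially. So $Z_\gamma$ is empty unless the weights of $\gamma$ are the differences $\sigma(\bfr_j)-\sigma(\bfr')$, up to a global sign convention. In that case $Z_\gamma=\prod_jZ_{\bfr_j}^\sst$. The function $W$ and the characteristic polynomials of $\xi$ are invariant, hence constant on the fibres of $Z_\gamma^+\to Z_\gamma$, and $W$ is additive on the product. This gives \eqref{Eqn/stratum}, where $e$ is the number of positive weights of $\gamma$ in $\rmT Z-\mathfrak{gl}_{\bfr'}=\rmT X_{\bfr'}$. The formula for $e$ holds because $X_{\bfr'}$ is symplectic.

The last claim is the argument of Atiyah--Bott \cite[\S 13]{AB83}, with coefficients. Let $K$ be the restriction of $\mathcal{L}_\psi(W)$ to the nilpotent locus, extended by zero. Suppose that an unstable stratum $\cS$ is closed in an open union of strata $\cU$. It suffices to show that $\Hc(\cU,K)\to\Hc(\cS,K)$ is surjective. Tensoring the Gysin morphism of $\cS\subset\cU$ with $K$ gives a map in the other direction. The composite is multiplication by the Euler class of the normal bundle on $\Hc(\cS,K)$, which is $\Hc([Z_\gamma/L],K)$ up to a shift.

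The central torus $\gamma(\Gm)\subset L$ acts trivially on $Z_\gamma$, and $K$ descends to $\overline{\cS}:=[Z_\gamma/(L/\gamma(\Gm))]$. So the dual of $\Hc([Z_\gamma/L],K)$ is $M[\tau]$, where $M:=\Hc(\overline{\cS},K)^\vee$ is bounded below and $\tau$ is the Chern class of a character which is non-trivial on $\gamma$. The Euler class is a non-zero multiple of a power of $\tau$, plus terms which raise the degree in $M$. It is therefore injective on $M[\tau]$, and surjective on $\Hc(\cS,K)$.
\end{proof}

\begin{lemma}\label{Lem/unstableVanishing}
We have $\Hc(\cX_\bfr^\sst,W)\simeq\Hc(\cX_\bfr,W)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the monoid of ranks of $\lambda$-modules. We claim that $\Hc(\cX_{\bfr'}^\sst,W)=0$ if $\bfr'\leq\bfr$ and $\bfr'\notin\Gamma$. Indeed, every decomposition of $\bfr'$ has a part outside $\Gamma$. By \eqref{Eqn/stratum} and induction on $\bfr'$, the unstable strata do not contribute, and $\Hc(\cX_{\bfr'},W)=0$ by \eqref{Eqn/Fourier}. By \ref{G1}, every non-trivial decomposition of $\bfr$ also has a part outside $\Gamma$. So the unstable strata of $\cX_\bfr$ do not contribute either.
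\end{proof}

\subsection{The semistable locus}

\begin{lemma}\label{Lem/support}
We have $\Hc(\cX_\bfr^\sst,W)\simeq\Hc(\cX_\bfr^{\sst,\nil},W)\otimes\bbL$.
\end{lemma}

\begin{proof}
Since $U$ acts freely, the stabiliser of a point $(U\cdot x,\xi)\in Z_\bfr$ is the unit group of the algebra of endomorphisms of $x$ commuting with $\xi$. A non-trivial idempotent of this algebra gives a cocharacter of the stabiliser on which $\chi$ is non-trivial. So the algebra is local at semistable points. If the orbit is closed in $Z_\bfr^\sst$, the stabiliser is also reductive, and hence equal to $\Gm$. It follows that all semistable points are stable, with stabiliser $\Gm$. As $\bfr$ is indivisible, we get $\cX_\bfr^\sst=\overline{Z}\times\mathrm{B}\Gm$, where $\overline{Z}$ is smooth and projective over $Z_\bfr/\!/\GL_\bfr$.

Let $D>0$ be a common multiple of the numbers $d_\Sigma-1$. Using \eqref{Eqn/trivialisation}, let $\Gm$ act on $\Res\cY_\Sigma$ by rescaling $t$ with weight $D/(d_\Sigma-1)$. Let it act with weight $D$ on the fibres of $\rmT^*R_I$ and trivially on $\fh$. This action preserves the projections to the $Y_\Sigma(\bfr)$, so it lifts to $Z_\bfr$ and commutes with $\GL_\bfr$. All limits at $0$ exist in $Z_\bfr$, hence in $Z_\bfr/\!/\GL_\bfr$, and hence in $\overline{Z}$.

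Write the Hamiltonian of $\xi$ on $\cY_\Sigma$ as $h_0+th_1+\cdots$, with $h_j$ a function on $Y_\Sigma(\bfr)$. Then $W$ has degree at most $D$. Its component $W_D$ is the sum of the Hamiltonian of $\xi$ on $\rmT^*R_I$ and of the functions $y\mapsto\res h_0(y)$ on the jet schemes. A jet $y$ is critical for $\res h_0$ exactly when $\mathrm{d}h_0$ vanishes at the $k_d$-point $y$, that is, when $\xi$ fixes $y$. So at a critical point $(x,\xi)$ of $W_D$, the element $\xi$ lies in the Lie algebra of the stabiliser of $(x,\xi)\in X_\bfr\times\fh$. On the semistable locus, this forces $\xi\in k\cdot\mathrm{Id}$.

Let $\overline{Z}{}^\circ\subset\overline{Z}$ be the open subset where $\xi$, acting on $\bigoplus_{i\in I}V_i$, has at least two eigenvalues. It is $\Gm$-stable and contains the limits of its points, because the eigenvalues are constant along orbits. By Lemma~\ref{Lem/vanishing}, $\Hc(\overline{Z}{}^\circ,W)=0$. The complement is $\overline{Z}{}^\nil\times\mathbb{A}^1$, where $\mathbb{A}^1$ acts by adding scalars to $\xi$. By \eqref{Eqn/traceMoment} and \ref{G1}, we have $\sum_{i\in I}\tr(\nu_i-\lambda_i)=0$, so $W$ does not depend on the second factor.
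\end{proof}

\begin{theorem}\label{Thm/purity}
The cohomology of $\fM_\lambda(\bfr)$ is pure and vanishes in odd degrees, and the formula of Theorem~\ref{MainThm/formula} holds.
\end{theorem}

\begin{proof}
Put $\fM:=\fM_\lambda(\bfr)$. Combining \eqref{Eqn/Fourier} with Lemmas~\ref{Lem/unstableVanishing}, \ref{Lem/support} and~\ref{Lem/strata}, we obtain
\begin{equation}\label{Eqn/embedding}
\Hc(\fM\times\mathrm{B}\Gm)\otimes\bbL^{\dim\fh-1}\simeq\Hc(\cX_\bfr^{\sst,\nil},W)\hookrightarrow\Hc(\cX_\bfr^\nil,W).
\end{equation}
The right-hand side is even by Proposition~\ref{Prop/nilpotent}. So $\Hc(\fM)$ is even, and the first claim follows by Poincar\'e duality.

Let $q^{\dim X_{\bfr'}/2}S_{\bfr'}^\sst$ be the trace of Frobenius on $\Hc(\cX_{\bfr'}^{\sst,\nil},W)$ and put $u=q^{-1}$. By \eqref{Eqn/stratum} and Proposition~\ref{Prop/nilpotent}, we have
\[
S=\prod_{\sigma\in\bbQ}\Bigl(1+\sum_{\sigma(\bfr')=\sigma}S_{\bfr'}^\sst z^{\bfr'}\Bigr)
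\]
modulo the monomials which do not divide $z^\bfr$. The only non-zero $\bfr'\leq\bfr$ of slope zero is $\bfr$, so $S_\bfr^\sst=[z^\bfr]\log S$. Since $\frac12\dim X_\bfr-\dim\fh=-\langle\bfr,\bfr\rangle$, the isomorphism in \eqref{Eqn/embedding} gives
\[
\vert\fM(\bbF_q)\vert=q^{1-\langle\bfr,\bfr\rangle}(q-1)\cdot[z^\bfr]\log S.
\]
Dividing by $q^{\dim\fM}$, we get the formula of Theorem~\ref{MainThm/formula} at $u=q^{-1}$. We may replace $q$ by any of its powers, so the formula holds identically.
\end{proof}

\begin{remark}
As in \cite{CBVdB04}, the result counts indecomposable representations. A point $x\in R(Q,\bfm;\bfr)$ extends to a $\lambda$-module if and only if $\sum_i\res\tr(\lambda_i\varphi_i)=0$ for all $\varphi\in\End(x)$. It is then absolutely indecomposable by \ref{G1}, and its extensions form an affine space of dimension $\dim\End(x)-\langle\bfr,\bfr\rangle$. For the specialisations considered above, the number of isomorphism classes of such $x$ over $\bbF_q$ is therefore $q^{1-\langle\bfr,\bfr\rangle}P(\fM)\vert_{u=q^{-1}}$. As $\fM$ is affine, this is a polynomial in $q$, and its coefficients are non-negative.
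\end{remark}

\section{Tautological classes}\label{Sect/tautological}

In this section, we complete the proof of Theorem~\ref{MainThm/purity}. Suppose that $\fM:=\fM_\lambda(\bfr)$ is not empty and put $n:=\dim\fM$.

As $\bfr$ is indivisible, $\GL_\bfr$ has a character of weight $-1$ on scalars. Twisting the $V_i$ by it gives a universal $\lambda$-module $\mathcal{M}$ on $\fM$. The \emph{tautological bundles} are $\cV_i:=\mathcal{M}_i/\epsilon\mathcal{M}_i$. Since $\fM$ is affine, we have $\mathcal{M}_i\simeq\cV_i\otimes k_{m_i}$.

\subsection{A compactification}

\begin{definition}
A \emph{graded module} $N$ consists of $k_{m_i}$-modules $N_i^0,N_i^1,N_i^2$ of dimension $m_ir_i$, not necessarily free, together with maps raising the degree by one. These are $k_{m_{ij}}$-linear maps $x_a$ for $a\colon i\to j$ in $\overline{Q}$ and $k_{m_i}$-linear maps $\zeta$ at each vertex, subject to
\[
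\zeta x_a=x_a\zeta,\qquad\sum_{t(a)=i}\sgn(a)\,T_a(x_ax_{a^*})=\lambda_i\zeta^2.
\]
We call $N$ \emph{semistable} if $\dim N'^2\geq\dim N'^0$ for every graded subspace $N'$ stable under all these operators, and \emph{stable} if the inequality is strict for $0\ne N'\ne N$.
\end{definition}

A $\lambda$-module $M$ of rank $\bfr$ gives a graded module $\rho(M)$, equal to $M$ in each degree, with $\zeta=\mathrm{Id}$. It is stable because $M$ is simple.

\begin{lemma}\label{Lem/homomorphisms}
If $N$ is semistable, any non-zero homomorphism $\rho(M)\to N$ or $N\to\rho(M)$ is an isomorphism.
\end{lemma}

\begin{proof}
A homomorphism $\rho(M)\to N$ has the form $(\varphi,\zeta\varphi,\zeta^2\varphi)$ with $x_a\varphi=\zeta\varphi x_a$. Semistability, applied to its image, gives $\Ker\varphi=\Ker\zeta\varphi=\Ker\zeta^2\varphi$. This kernel is then a subrepresentation of $M$, so it vanishes by Lemma~\ref{Lem/simple}. We conclude by comparing dimensions. Dually, the three components of a homomorphism $N\to\rho(M)$ have the same image, which is a subrepresentation of $M$.
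\end{proof}

\begin{lemma}\label{Lem/compactification}
Let $\pi\colon E\to\fM$ be the bundle of lines in $\bigoplus_i\mathcal{M}_i$. There is a smooth projective compactification $\overline{E}$ of $E$ carrying a family of semistable graded modules, which agrees on $E$ with $\pi^*\rho(\mathcal{M})$ up to a line bundle. No point of $\overline{E}\setminus E$ carries a module of the form $\rho(M)$.
\end{lemma}

\begin{proof}
Consider pairs $(N,v)$, where $N$ is semistable and $v\in\bigoplus_iN_i^0$ lies in no proper submodule $N'$ with $\dim N'^0=\dim N'^2$. They have a fine moduli space $E'$, projective over the moduli space of semisimple modules \cite{Kin94,ER09}. The latter is a point, because the only oriented cycles are powers of the nilpotent operators $\epsilon$. So $E'$ is projective.

As $\rho(M)$ is stable, we have a morphism $E\to E'$. Choose a smooth projective compactification $\overline{E}$ to which it extends. The points of $\overline{E}$ where $\zeta$ is invertible and $N^0$ is locally free form an open subset, which maps to $\fM$. It contains $E$ as a dense subset. Since $\pi$ is proper, it is equal to $E$.
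\end{proof}

\subsection{The class of the graph}

We use the following result of Markman.

\begin{lemma}\label{Lem/Markman}
\emph{\cite[Lem.\ 4]{Mar02}} Let $C^0\overset{\delta^0}{\to}C^1\overset{\delta^1}{\to}C^2$ be a complex of vector bundles on a smooth quasi-projective variety, and let $\Delta$ be a smooth closed subvariety of even codimension $n\geq2$. Suppose that $\Coker(\delta^{0\vee})$ and $\Coker(\delta^1)$ are line bundles on $\Delta$, and that $\rk C^1-\rk C^0-\rk C^2=n-2$. Then $c_n(C^1-C^0-C^2)=[\Delta]$.
\end{lemma}

\begin{theorem}\label{Thm/tautological}
The ring $\HH^*(\fM,\bbQ)$ is generated by the Chern classes of the $\cV_i$. In particular, $\fM$ is connected.
\end{theorem}

\begin{proof}
On $\fM\times\overline{E}$, consider the complex whose fibre at $(M,N)$ is
\[
\bigoplus_i\Hom_{k_{m_i}}(M_i,N_i^0)\overset{\delta^0}{\longrightarrow}\bigoplus_{a\colon i\to j}\Hom_{k_{m_{ij}}}(M_i,N_j^1)\overset{\delta^1}{\longrightarrow}\bigoplus_i\Hom_{k_{m_i}}(M_i,N_i^2),
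\]
where $a$ runs over $\overline{Q}_1$ and
\[
\delta^0(\varphi)_a=x_a\varphi-\zeta\varphi x_a,\qquad\delta^1(\eta)_i=\sum_{t(a)=i}\sgn(a)\,T_a(x_a\eta_{a^*}+\zeta\eta_ax_{a^*}).
\]
The relations give $\delta^1\delta^0(\varphi)_i=\lambda_i\zeta^2\varphi_i-\zeta^2\varphi_i\lambda_i=0$. Since $\mathcal{M}_i\simeq\cV_i\otimes k_{m_i}$, each term is a direct sum of external tensor products of a bundle $\cV_i^\vee$ with a vector bundle on $\overline{E}$, even where $N$ is not locally free. We have $\rk C^1-\rk C^0-\rk C^2=-2\langle\bfr,\bfr\rangle=n-2$.

The kernel of $\delta^0$ at $(M,N)$ is $\Hom(\rho(M),N)$. The ring $k_{m_i}$ is self-injective, so the pairing $\res\tr$ identifies the dual of $\Hom_{k_{m_i}}(M_i,N_i^2)$ with $\Hom_{k_{m_i}}(N_i^2,M_i)$. By \eqref{Eqn/trace}, the kernel of $\delta^{1\vee}$ consists of the $\varphi'$ with $\varphi'x_a=x_a\varphi'\zeta$, so it is $\Hom(N,\rho(M))$.

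Let $\Delta\subset\fM\times\overline{E}$ be the graph of $\pi$. It is smooth of codimension $n$, and closed because $\pi$ is proper. By Lemmas~\ref{Lem/homomorphisms} and~\ref{Lem/compactification}, both kernels vanish outside $\Delta$ and are one-dimensional on $\Delta$. If $n=0$, the ranks prevent them from vanishing simultaneously, so $\fM$ is a point. Suppose that $n\geq2$. Each of $\Coker(\delta^{0\vee})$ and $\Coker(\delta^1)$ is a line bundle on a closed subscheme with support $\Delta$. Over this subscheme there is locally a nowhere vanishing homomorphism between the two families, hence an isomorphism. So the subscheme is $\Delta$, and Lemma~\ref{Lem/Markman} applies.

We obtain $[\Delta]=\sum_j\kappa_j\boxtimes\kappa'_j$, where the $\kappa_j$ are polynomials in the Chern classes of the $\cV_i$. For $\beta\in\HH^*(\overline{E})$, it follows that
\[
\pi_*(\beta\vert_E)=\sum_j\kappa_j\int_{\overline{E}}\kappa'_j\beta.
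\]
By Theorem~\ref{Thm/purity}, the projective bundle $E$ has pure cohomology. So $\HH^*(\overline{E})\to\HH^*(E)$ is surjective \cite[Cor.\ 3.2.17]{Del71}. The map $\pi_*$ is also surjective, so the $\kappa_j$ span $\HH^*(\fM)$.
\end{proof}

This completes the induction, and the proofs of Theorems~\ref{MainThm/purity} and~\ref{MainThm/formula}.

\section{Applications}

In this section, we treat open de Rham spaces and relate framed quiver varieties to highest-weight modules.

\subsection{Open de Rham spaces}\label{Sect/deRham}

We recall the setting of \cite{HWW23}. Fix a rank $n$ and finitely many poles on $\mathbb{P}^1$, at least one of which is irregular. At a simple pole, fix a diagonal residue. At a pole of order $m\geq2$, fix a diagonal polar part whose leading coefficient has distinct eigenvalues. The open de Rham space is the Hamiltonian reduction by $\GL_n$ of the product of the corresponding coadjoint orbits of the groups $\GL_n(k_m)$. The data are generic if the traces of the residues sum to zero, and if for $0<n'<n$ no choice of $n'$ diagonal entries from each residue sums to zero.

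By \cite[\S 6]{HWW23}, which follows \cite{Yam10}, this space is $\fM_\lambda(\bfr)$ for a star-shaped quiver. The central vertex has rank $n$ and multiplicity one. A pole of order $m$ gives a leg of constant multiplicity $m$, with ranks $n-1,\ldots,1$ if $m\geq2$. Along a leg, the $\lambda_i$ are the successive differences of the distinct diagonal entries of the polar part, viewed in $k_m$.

\begin{proof}[Proof of Theorem~\ref{MainThm/deRham}]
The multiplicities are nested and $\bfr$ is indivisible. It remains to check that $\lambda$ is generic. Consider a $\lambda$-module or a $\lambda^{(d)}$-module supported on a leg. Modulo $\epsilon$, it is a module over a deformed preprojective algebra of type $A$. The value of the parameter on any root is a difference of two distinct eigenvalues, so the module is zero \cite[Thm.\ 3.3]{CB01}. This gives \ref{G2}.

If \ref{G1} fails, there is a $\lambda$-module $M'\oplus M''$ of rank $\bfr$ with both summands non-zero. By the above, both have non-zero rank at the central vertex. The corresponding connection is then a direct sum of two connections of smaller rank. The residue theorem for one summand contradicts the genericity of the residues. So Theorem~\ref{MainThm/purity} applies.
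\end{proof}

\subsection{Weights of highest-weight modules}

Let $C=(c_{ij})$ be the symmetrisable Cartan matrix of $(Q,\bfm)$. For $i\ne j$, the entry $-c_{ij}$ is $m_j/m_{ij}$ times the number of edges between $i$ and $j$. Let $\Lambda:=\sum_if_i\varpi_i$, and let $L(\Lambda)$ be the irreducible module of highest weight $\Lambda$ over the associated Kac--Moody algebra. In this subsection, $\alpha_i$ denotes a simple root.

\begin{proposition}\label{Prop/weights}
For generic $\lambda$, the polynomial $P(\fM_\lambda(\bfr,\bff))$ depends only on the Weyl group orbit of $\Lambda-\sum_ir_i\alpha_i$. It is non-zero if and only if $\Lambda-\sum_ir_i\alpha_i$ is a weight of $L(\Lambda)$.
\end{proposition}

\begin{proof}
We recall the reflection isomorphism of \cite{Yam10,TY}. The arrows at $i$ amount to $k_{m_i}$-linear maps $V_i\to\widetilde{V}_i\to V_i$ with composite $\lambda_i$, where $\widetilde{V}_i$ is free of rank $n_i=f_i-\sum_{j\ne i}c_{ij}r_j$. Suppose that $\lambda_i$ is a unit. Up to $\GL_{r_i}(k_{m_i})$, these maps are equivalent to the endomorphism $\lambda_ie$ of $\widetilde{V}_i$, where $e$ is an idempotent of rank $r_i$. In particular, $r_i\leq n_i$ if the variety is not empty.

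The other moment maps depend linearly and equivariantly on $\lambda_ie$. Replacing it by $\lambda_ie-\lambda_i=-\lambda_i(1-e)$ therefore shifts them by scalars. This gives $\fM_\lambda(\bfr,\bff)\simeq\fM_{\lambda'}(\bfr',\bff)$, where $r'_i=n_i-r_i$, the other ranks are unchanged, and $\lambda\mapsto\lambda'$ is a linear automorphism. By Theorem~\ref{MainThm/formula}, we may choose $\lambda$ such that $\lambda_i$ is a unit and both parameters are generic. This proves the first claim.

Suppose that the variety is not empty. Reflecting until $\sum_ir_i$ is minimal, we may assume that the weight is dominant. By Lemma~\ref{Lem/simple}, each connected component of the support of $\bfr$ meets the support of $\bff$. So we have a weight of $L(\Lambda)$, by \cite[Prop.\ 11.2]{Kac90}.

Conversely, suppose that we have a weight of $L(\Lambda)$. By \cite[Thm.\ B]{HJV26}, the zero fibre of $(\mu_i)_{i\in Q_0}$ contains a stable point, and its stabiliser is trivial by \cite[Prop.\ 3.3]{HJV26}. The moment map is smooth there, so its image contains a neighbourhood of zero. Being homogeneous, it is surjective.
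\end{proof}

We finish with two examples comparing the generic fibre with the zero fibre. Stability is as in \cite[Def.\ 3.1]{HJV26}: no non-zero subrepresentation of the unframed part is killed by the maps to the framing.

\begin{example}\label{Exmp/B2}
Let $Q$ be the quiver $1\to2$, with $\bfm=(1,2)$, $\bff=(0,1)$ and $\bfr=(1,1)$. The only block is $\{2\}$, and $P(Y_\Sigma)$ is the Gaussian binomial coefficient $\binom{r_1+r_\infty}{r_2}_u$. The monomials $z_1$, $z_\infty$, $z_1z_2$ and $z_2z_\infty$ have coefficient $u/(1-u)$ in $S$. The coefficient of $z_2$ is zero, and that of $z_1z_2z_\infty$ is $(1+u)/(1-u)^2$. Hence
\[
P(\fM_\lambda(\bfr,\bff))=\frac{1+u-2u^2}{1-u}=1+2u.
\]
For $\lambda=0$, stability forces the map from $V_2$ to the framing to be invertible. The quotient of the stable locus is then $\rmT^*\mathbb{P}^1$, with Poincar\'e polynomial $1+u$.
\end{example}

\begin{example}\label{Exmp/A2}
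Take the same quiver with $\bfm=(2,2)$ and $\bff=\bfr=(1,1)$. The nilpotent quiver variety of \cite{HJV26} has two components, on each of which one of the two arrows between $1$ and $2$ vanishes. Each is isomorphic to $\rmT\mathbb{P}^1$, and they meet in one point. So the variety has $2q^2+2q-1$ points over $\bbF_q$, and it has no decomposition into affine spaces.
\end{example}

\end{document}
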